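\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\ep}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\Si}{\Sigma}
\newcommand{\Sb}{\overline S}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\dv}{\operatorname{div}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Hyperbolic fillings of least renormalized volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}\label{intro}

A closed Riemann surface is the conformal infinity of infinitely many
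hyperbolic 3-manifolds. The one of least renormalized volume gives the
leading term of the partition function in the AdS/CFT correspondence, and
it has been conjectured to be a handlebody. In this paper we disprove the
conjecture in every sufficiently large genus, by determining the minimizer
exactly on an open set of moduli.

Let $\Si$ be a closed Riemann surface, possibly disconnected, whose
components have genus at least $2$. Lengths, the injectivity radius
$\inj\Si$, and areas $|E|$ refer to its hyperbolic metric $h_0$. A
\emph{filling} of $\Si$ is an oriented convex cocompact hyperbolic
3-manifold $(X,g_+)$ without closed components, together with an
identification of its conformal boundary with $\Si$. Two fillings are the
same if some isometry between them induces the identity on $\Si$. If $r$
is the geodesic defining function of a conformal metric $h$ on $\Si$, then
\begin{equation}\label{expansion}
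\Vol(\{r>\ep\})=\tfrac12\Area(h)\,\ep^{-2}-\pi\chi(\Si)\log\frac2\ep
+W(X,h)+o(1).
\end{equation}
The renormalized volume is $V_R(X)=W(X,h_0)$. This is the normalization of
\cite{BBB,CGS}: it assigns volume zero to the Fuchsian filling
$dt^2+\cosh^2t\,h_0$ of $S\sqcup\Sb$, where $\Sb$ is the mirror image of a
connected surface $S$.

The conjecture that handlebodies always dominate goes back to Yin \cite{Y}
and is stated in general form in \cite[\S3.1]{MaRW}. Maxfield, Ross and
Way \cite{MRW} tested it numerically in genus $2$ against one family of
competitors. The problem of finding the filling of least volume is
Question 1.1 of Cremaschi, Giovannini and Schlenker \cite{CGS}, and the
expectation that the answer is a handlebody is also discussed in the survey
\cite{S2}. Our main result is the following.

\begin{theorem}\label{main}
There is $c>0$ such that for every sufficiently large $g$, the moduli space
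$\cM_g$ contains a nonempty open set of connected surfaces $\Si$ with these
properties:
\begin{itemize}
\item $V_R$ attains its infimum over all fillings of $\Si$ at exactly one
filling $X_\Si$.
\item $X_\Si$ is not a handlebody. It is homeomorphic to the product of a
closed surface and an interval with one or two 1-handles attached.
\item Every handlebody filling $X$ of $\Si$ satisfies
$V_R(X)\geq V_R(X_\Si)+cg$.
\end{itemize}
\end{theorem}

We deduce Theorem~\ref{main} from a solution of the same minimization
problem for $S\sqcup\Sb$. Let $\cM_g^R\subset\cM_g$ be the set where
$\inj S\geq R$. For fixed $R$, its share of the Weil--Petersson volume of
$\cM_g$ has a positive limit as $g\to\infty$ (\cite{MP}).

\begin{theorem}\label{fuchsian}
There is $R>0$ such that the following holds for all $S\in\cM_g^R$ outside
a set whose relative Weil--Petersson volume tends to $0$ as $g\to\infty$.
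The Fuchsian manifold is the unique minimizer of $V_R$ among all fillings of
$S\sqcup\Sb$, of any topology. Moreover, there is $c(S)>0$ such that every
other filling has $V_R\geq c(S)$.
\end{theorem}

For competitors with incompressible boundary, $V_R\geq0$ is a theorem of
Bridgeman, Brock and Bromberg \cite{BBB}; see also \cite{VP1}. With
compressible boundary $V_R$ is unbounded below (\cite{BC,SW}), and surfaces
with sufficiently short curves bound handlebodies of negative volume
(\cite{VP2,CGS}). So Theorem~\ref{fuchsian} cannot hold for all $S$. The
papers \cite{VP2,CGS} were motivated by Maldacena's conjecture that some
pair of handlebodies always beats the Fuchsian filling, and that conjecture
necessarily fails for the surfaces in Theorem~\ref{fuchsian}. To identify
the minimizer one must also exclude connected competitors which differ from
the Fuchsian manifold over a very small part of $S$. An estimate with an
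error proportional to $g$ cannot do this, however small the constant. We
use instead a sharp inequality, valid in every genus.

Suppose $X$ is connected and $\Si=S_+\sqcup S_-$ with both parts nonempty.
Let $u$ be the harmonic function on $X$ with boundary values $\pm1$ on
$S_\pm$. The compactification $(1-u^2)g_+$ induces a metric $e^{2\om}h_0$
on $\Si$. Set $F_s=\{u=\tanh s\}$.

\begin{theorem}\label{ineq}
With this notation,
\begin{equation}\label{maineq}
\begin{split}
V_R(X)\geq{}&\frac14\int_\Si\left(|\nabla\om|^2+e^{2\om}-1-2\om\right)dA\\
&+\pi\int_0^\infty\big(\chi(\Si)-\chi(F_s)-\chi(F_{-s})\big)\,ds.
\end{split}
\end{equation}
\end{theorem}

Equality holds for Fuchsian manifolds. For quasi-Fuchsian manifolds both
integrands are nonnegative, so \eqref{maineq} strengthens the positivity
theorem of \cite{BBB} in that case.

The strategy for Theorem~\ref{ineq} comes from Chang, Fang and Graham
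\cite{CFG}. They compute the renormalized volume by integrating a
divergence identity in a compactification obtained from a linear equation.
They also use the fact that the volume is a conformal primitive of a local
invariant to show that Einstein boundary metrics are extremal. We combine
these two ideas. The compactification is $(1-u^2)g_+$, and the first
integral in \eqref{maineq} is the amount by which its boundary metric fails
to be extremal. (For surfaces the extremal property is already in
\cite{KS}.) The divergence identity is an instance of Stern's level set
method \cite{St}; see \cite{AMO,KOP} for related formulas in positive mass
theorems.

Theorem~\ref{ineq} is proved in \S\ref{renormvol}. In \S\ref{levels} we show
that the first integral absorbs the second if $\om$ is nearly zero on most
of $\Si$ and small subsets of $\Si$ carry little topology. These conditions
are obtained in \S\ref{firstvar} and \S\ref{random}. There we use a
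finite-time version of the descent argument of \cite{BBB} and a count in the
spirit of \cite{GPY,FKM}. Theorem~\ref{main} is proved in
\S\ref{handles}. The proofs give no explicit genus, and they do not decide
the particular comparison with twisted interval bundles tested in
\cite{MRW}.

\section{Renormalized Volume}\label{renormvol}

Write each component of $X$ as $\HH^3/\Gamma$, with limit set $\Lambda$ and
domain of discontinuity $\Omega$. We use upper half-space coordinates
$(z,y)$, and write $\rho^2|dz|^2$ for the lift of $h_0$ to $\Omega$. The
letters $c$, $C$ denote positive constants, which in
\S\S\ref{levels}--\ref{random} are absolute unless otherwise stated.

For boundary dimension two, the conformal variation formula recalled in
\cite{CFG} reads $\delta W=-\frac12\int K_h\om\,dA_h$, where $K_h$ is the
Gauss curvature. Integration along $e^{2s\om}h$ gives
\begin{equation}\label{polyakov}
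W(X,e^{2\om}h)=W(X,h)-\frac14\int_\Si\left(|\nabla\om|_h^2+2K_h\om\right)dA_h.
\end{equation}
Set
$$
J_h(\om)=\int_\Si\left(|\nabla\om|_h^2+2K_h\om+e^{2\om}\right)dA_h,
\qquad m(h)=\min J_h.
$$
The functional $J_h$ is strictly convex and is critical when
$e^{2\om}h=h_0$. Therefore
\begin{equation}\label{VRm}
V_R(X)=W(X,h)-\tfrac14\big(m(h)-|\Si|\big).
\end{equation}

Now let $X$ and $u$ be as in Theorem~\ref{ineq}, and let $\Omega_\pm$ be the
preimage of $S_\pm$. Since $\Lambda$ has measure zero, the Poisson formula
gives
\begin{equation}\label{poisson}
v:=\frac{1-u}2=y^2\Phi,\qquad
\Phi(z,y)=\frac1\pi\int_{\Omega_-}\frac{d^2\zeta}{(|z-\zeta|^2+y^2)^2}.
\end{equation}
Near $\Omega_+$ the function $\Phi$ is smooth, positive and even in $y$, and
\begin{equation}\label{omega}
e^{2\om}\rho^2=4\Phi(z,0)\qquad\text{on }\Omega_+.
\end{equation}
The same holds with the signs interchanged.

Write $u=\tanh t$ and $w=|\nabla t|$. Where $w>0$, set $\nu=\nabla t/w$ and
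let $B$, $H=\dv\nu$ and $K$ be the second fundamental form, mean curvature
and Gauss curvature of the level sets.

\begin{proposition}\label{divergence}
Where $w>0$, the vector field $Z=uw\nabla t-\nabla w$ satisfies
$\dv Z\leq 2+Kw$.
\end{proposition}

\begin{proof}
Harmonicity of $u$ means $\Delta t=2uw^2$. Since $\Delta t=w_\nu+wH$, we
have $w_\nu=w(2uw-H)$. Bochner's formula gives
$$
\Delta w=w|B|^2+w^{-1}|\nabla^\top w|^2+2(1-u^2)w^3+4uww_\nu-2w,
$$
where $\nabla^\top$ is the tangential gradient. Also
$\dv(uw\nabla t)=(1+u^2)w^3+uww_\nu$. Hence
\begin{equation}\label{divZ}
\dv Z=(3u^2-1)w^3-3uww_\nu+2w-w|B|^2-w^{-1}|\nabla^\top w|^2.
\end{equation}
The Gauss equation can be written
$|B|^2=\frac34H^2+\frac12|\mathring B|^2-K-1$. Substituting this and the
formula for $w_\nu$, we obtain
$$
\dv Z=3w-w^3+Kw-\tfrac34w(H-2uw)^2-\tfrac12w|\mathring B|^2
-w^{-1}|\nabla^\top w|^2.
$$
Finally, $3w-w^3\leq2$.
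\end{proof}

\begin{proof}[Proof of Theorem~\ref{ineq}]
By \eqref{poisson}, $u$ has no critical points near infinity. Being real
analytic, it has finitely many critical values. Let $X_b=\{|t|\leq b\}$
with $b$ large. We first show that the outward flux of $Z$ satisfies
\begin{equation}\label{flux}
\operatorname{Flux}(Z,\partial X_b)\leq2\Vol(X_b)+2\pi\int_{-b}^b\chi(F_s)\,ds.
\end{equation}
Let $\theta$ be smooth and nondecreasing, equal to $0$ near $0$ and to $1$
on $[1,\infty)$. Since $|\nabla w|$ is bounded on $X_b$ and
$\langle Z,\nabla w\rangle\leq w^2|\nabla w|$,
$$
\dv\big(\theta(w/\delta)Z\big)\leq\theta(w/\delta)\dv Z+O(\delta).
$$
By \eqref{divZ}, $\dv Z$ is bounded above on $X_b\cap\{w>0\}$. Letting
$\delta\to0$, monotone convergence shows that $\dv Z$ is integrable on this
set and that its integral is at least the flux. The coarea formula,
Proposition~\ref{divergence} and the Gauss--Bonnet theorem now give
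\eqref{flux}.

Next we let $b\to\infty$. Put $h=e^{2\om}h_0$ and let $r$ be its geodesic
defining function. Both $r$ and $2e^{-|t|}$ have the form
$ye^\om\rho\,(1+O(y^2))$. So $|t|=\log(2/r)-ar^2+O(r^3)$ for a function
$a$ on $\Si$, and this expansion may be differentiated. The volume form is
$r^{-3}(1-\frac12K_hr^2+O(r^4))\,dr\,dA_h$. Modulo $O(r^3)$, we get
$$
w=1+2ar^2,\qquad |u|=1-\tfrac12r^2,\qquad \Delta|t|=2+K_hr^2,
$$
and $\Delta t=2uw^2$ forces $8a=K_h+1$.

Set $\ep=2e^{-b}$. Modulo relative errors $O(\ep^3)$, on $\partial X_b$ we
have $r=\ep(1-a\ep^2)$, the area element is
$\ep^{-2}(1+(2a-\frac12K_h)\ep^2)\,dA_h$, and the outward normal component
of $Z$ is $1+(8a-\frac12)\ep^2$. Together with \eqref{expansion} this gives
\[
\begin{split}
\operatorname{Flux}(Z,\partial X_b)&=\Area(h)\ep^{-2}
+\int_\Si\left(10a-\tfrac12-\tfrac12K_h\right)dA_h+o(1),\\
2\Vol(X_b)&=\Area(h)\ep^{-2}-2\pi\chi(\Si)b+2W(X,h)+\int_\Si2a\,dA_h+o(1).
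\end{split}
\]
Thus \eqref{flux} becomes
$$
W(X,h)\geq\frac14\int_\Si(K_h+1)\,dA_h
+\pi\int_0^\infty\big(\chi(\Si)-\chi(F_s)-\chi(F_{-s})\big)\,ds.
$$
The first integral equals $\int(e^{2\om}-1)\,dA$. By \eqref{polyakov},
$V_R(X)=W(X,h)+\frac14\int(|\nabla\om|^2-2\om)\,dA$, and \eqref{maineq}
follows.
\end{proof}

\section{Level Sets}\label{levels}

In this section $X$ is a connected filling of $\Si=S_+\sqcup S_-$, where
$S_\pm$ are connected of genus $g$. Write $\Psi(\om)=e^{2\om}-1-2\om$. No
component of a regular level set $F_s$ is a sphere, because $X$ is
irreducible and $u$ obeys the maximum principle.

Since $\sqrt v$ is a smooth defining function for $S_+$, one gradient line
of $v$ issues from each $x\in S_+$. The points whose lines reach a given
regular level $F_s$ form an open set, and the flow embeds this set in $F_s$.
The next lemma is stated for $S_+$ and holds symmetrically for $S_-$.

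\begin{lemma}\label{lines}
There are absolute constants $R_0$, $C_1$, $\eta>0$ such that if
$\inj\Si\geq R_0$, then $|\nabla\om|\leq C_1$, and the line from $x\in S_+$
reaches $F_s$, $s\geq0$, whenever $\om(x)\geq C_1-s$ or $\om(x)\geq-2\eta$.
\end{lemma}

\begin{proof}
Choose coordinates so that $x$ lifts to $0$ and the universal covering
$f:\DD\to\Omega$ of the component containing $0$ is
$f(\zeta)=\zeta+O(\zeta^3)$. Then $\rho(0)=2$ and $\nabla\rho(0)=0$. The
map $f$ is injective on $|\zeta|<\lambda:=\tanh(R_0/2)$, so
$$
1/f(1/\zeta)=\zeta+\sum_{n\geq1}b_n\zeta^{-n}
$$
is univalent on $|\zeta|>1/\lambda$. It omits the set
$E=\{1/\zeta:\zeta\in\Omega_-\}$. By Koebe's theorem
$E\subset\{|\xi|\leq2/\lambda\}$, and we may assume $2/\lambda\leq3$. From
\eqref{poisson},
\begin{equation}\label{PhiE}
\Phi(z,y)=\frac1\pi\int_E\frac{d^2\xi}{(|1-z\xi|^2+y^2|\xi|^2)^2}.
\end{equation}
So \eqref{omega} and the area theorem give
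\begin{equation}\label{areathm}
e^{2\om(x)}=\Phi(0,0)=\frac1\pi\int_Ed^2\xi
\leq\lambda^{-2}-\sum_{n\geq1}n|b_n|^2\lambda^{2n}.
\end{equation}

By \eqref{PhiE}, the Euclidean gradient of $\log\Phi$ is bounded by an
absolute constant on $|z|^2+y^2\leq1/36$. This bounds $|\nabla\om(x)|$. The
gradient lines of $v$ are the integral curves of
$\partial_y+\frac y2\nabla_{\rm eucl}\log\Phi$. Hence the line from the
origin rises to a definite height within this ball, and there
$v\geq ce^{2\om(x)}$. On $F_s$ we have $v\leq e^{-2s}$, so the first
criterion follows.

For the second, consider a sequence of examples with $R_0\to\infty$ and
$\liminf\om(x)\geq0$. By \eqref{areathm} each $b_n\to0$, so the univalent
maps converge to the identity. Thus $E$ eventually lies in any given
neighborhood of $\overline\DD$, and its area tends to $\pi$. By
\eqref{PhiE}, $\Phi$ converges smoothly near $\{0\}\times[0,2]$ to the
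function obtained from $E=\DD$. In that case the line is the vertical axis,
on which $v=y^2/(1+y^2)$ has no critical point. So the line from $x$
eventually passes the level $v=1/2$, which is $F_0$.
\end{proof}

Call a surface $S$ of genus $g$ \emph{$(\ep,\delta)$-robust} if the
complement of any union of $n\leq\delta g$ closed unit balls contains a
connected subsurface of genus at least $g-\ep n$.

\begin{proposition}\label{local}
There are absolute constants $\ep_0,c_0>0$ with the following property.
Suppose that $\inj\Si\geq R_0$, that $S_\pm$ are $(\ep_0,\delta)$-robust,
and that $|\{\om<-\eta\}|\leq c_0\delta g$. If $V_R(X)<c_0$, then $X$ is
quasi-Fuchsian.
\end{proposition}

\begin{proof}
For $s\geq0$ choose a maximal 1-separated subset of
$\{x\in S_+:\om<-2\eta,\ \om<C_1-s\}$, and let $n(s)$ be its cardinality.
The balls of radius $\min(\frac12,\eta/C_1)$ about its points are disjoint
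and lie in
$$
E_s=\{x\in S_+:\om<-\eta,\ \om<C_1+\eta-s\}.
$$
So $n(s)\leq C|E_s|$, which is at most $\delta g$ if $c_0$ is small. By
Lemma~\ref{lines}, the complement of $n(s)$ unit balls in $S_+$ embeds in
$F_s$. Hence one component of $F_s$ has genus at least $g-\ep_0n(s)$. The
others are not spheres, so $\chi(S_+)-\chi(F_s)\geq-C\ep_0|E_s|$. Moreover,
$$
\int_0^\infty|E_s|\,ds=\int_{S_+\cap\{\om<-\eta\}}(C_1+\eta-\om)\,dA
\leq C\int_{S_+}\Psi(\om)\,dA.
$$
Treat $S_-$ and $F_{-s}$ in the same way. For small $\ep_0$,
Theorem~\ref{ineq} then gives $V_R(X)\geq\frac18\int_\Si\Psi(\om)\,dA$.

If $\om<-2\eta$ at some point, the gradient bound makes the last integral at
least an absolute constant. So for small $c_0$ we have $\om\geq-2\eta$
everywhere, and all lines from $S_+$ reach $F_0$. The part they sweep out
before reaching $F_0$ is open and closed in $\{u>0\}$. It is all of
$\{u>0\}$, since by the maximum principle every component of this set
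extends to $S_+$. Its closure is $\{u\geq0\}$, since $u$ has no local
maximum. The same applies to $S_-$. Thus $X$ is a product, and hence
quasi-Fuchsian.
\end{proof}

\begin{proposition}\label{gap}
If $\inj S\geq R_0$, there is $c(S)>0$ such that every quasi-Fuchsian
filling of $S\sqcup\Sb$ with $V_R<c(S)$ is Fuchsian.
\end{proposition}

\begin{proof}
In such a filling each regular $F_s$ maps to $S$ with degree one. So
$\chi(F_s)\leq\chi(S)$ by Kneser's inequality, and
$V_R\geq\frac14\int\Psi(\om)\,dA\geq0$. Along a sequence with $V_R\to0$, the
gradient bound gives $\om\to0$ uniformly. Here \eqref{areathm} holds with
$\lambda=1$, and the Schwarzian derivative of $f$ at $0$ is $-6b_1$. So the
Bers coordinate of the marked surface $S_-$ tends to $0$. These marked
surfaces all lie in one orbit of the mapping class group, which is discrete.
Therefore the coordinate is eventually $0$.
\end{proof}

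\section{First Variation}\label{firstvar}

We now turn to the hypothesis on $\om$ in Proposition~\ref{local}. The
filling $X$ may be disconnected. We first recall some known facts.

\begin{itemize}
\item (\cite{MT}) Each point of the Teichm\"uller space of $\Si$ is the
marked conformal boundary of a unique convex cocompact structure on the
manifold $X$. We call these structures the deformations of $X$.

\item (\cite{DE}) Surfaces at Teichm\"uller distance at most $T$ are
bilipschitz equivalent, with a constant depending only on $T$.

\item (\cite{KS}, \cite[Corollary 3.11]{S1}) Let $\phi$ be the quadratic
differential on $\Si$ given by the Schwarzian derivative of the universal
coverings $\DD\to\Omega$. Then $V_R$ is smooth on Teichm\"uller space, and
$dV_R(\mu)$ is a universal nonzero multiple of
$\operatorname{Re}\int\phi\mu$. So the norm of $dV_R$ for the Teichm\"uller
metric is a universal multiple of $\int_\Si|\phi|$.

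\item (\cite[\S2]{BBB}) Let $\cH$ be the convex hull of $\Lambda$ and
$\Pi:\Omega\to\cH$ the nearest point retraction. Thurston's metric
$\rho_T(z)\geq\rho(z)$ is the infimum at $z$ of the hyperbolic densities of
the round discs in $\Omega$ containing $z$. It equals the density at $z$ of
the visual metric from $\Pi(z)$, and $\Pi$ is 1-Lipschitz for $\rho_T$. We
also write $\Pi$ for the induced map $\Si\to X$.

\item (\cite[\S3.2]{BBB}) Let $V_C$ be the volume of the convex core, and let
$L=\int_\Si(\rho_T^2/\rho^2-1)\,dA$, which is the length of the bending
lamination. Then
\begin{equation}\label{core}
V_R\geq V_C-\tfrac12L.
\end{equation}
This is \eqref{VRm} for Thurston's metric, combined with $m(h)\leq J_h(0)$.
\end{itemize}

If $\Omega$ has injectivity radius at least $R$, the theorems of Koebe and
Nehari, applied to embedded balls, give
\begin{equation}\label{koebe}
\rho_T\leq4\coth(R/2)\,\rho,\qquad
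\int_\Si|\phi|\leq\tfrac32\coth^2(R/2)\,|\Si|.
\end{equation}
In particular, $\rho_T\leq5\rho$ and $V_R\geq-12|\Si|$ when $\inj\Si\geq3$.
On $\Pi^{-1}(B(q,1))$, the density $\rho$ is at most $e$ times the visual
density from $q$. Hence
\begin{equation}\label{fiber}
|\Pi^{-1}(B(q,1))|\leq4\pi e^2\qquad\text{for all }q\in\HH^3.
\end{equation}

\begin{proposition}\label{deform}
For each $\ep>0$ there is $R$ such that if $\inj\Si\geq R$ and
$V_R(X)\leq|\Si|/R$, then $X$ has a deformation $X'$ at Teichm\"uller
distance at most $1$ with
$$
V_R(X')\leq V_R(X),\qquad V_C(X')+L(X')\leq\ep|\Si|.
$$
\end{proposition}

\begin{proof}
We first show that $L/|\Si|\to0$ along any sequence with $\inj\Si\to\infty$
and $|\Si|^{-1}\int|\phi|\to0$. By averaging, the integral of $|\phi|$ over
$B(x,1)$ tends to $0$ uniformly for $x$ outside a set of area $o(|\Si|)$.
The normalized covering maps centered at such points are univalent on discs
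exhausting $\DD$. Any limit has vanishing Schwarzian, so is a M\"obius map.
Hence $\rho_T/\rho\to1$ at these points. Elsewhere we use
$\rho_T\leq5\rho$.

Put $\mathcal V=V_R/|\Si|$ and let $d$ be Teichm\"uller distance. We claim
that for each $\beta>0$, every filling with $\inj\Si$ large enough has
$\mathcal V\geq-\beta$. Suppose $\mathcal V(X)\leq0$ and fix a large $T$. If
$\inj\Si$ is large in terms of $T$, the injectivity radius stays large on
the closed ball of radius $T$ about $X$, and $\mathcal V\geq-12$ there. So
$\mathcal V+13\,d(X,\cdot)/T$ attains its minimum over this compact ball at
an interior point $X''$. At $X''$ the norm of $d\mathcal V$ is at most
$13/T$. For large $T$, the first paragraph and \eqref{core} give
$\mathcal V(X)\geq\mathcal V(X'')\geq-\beta$.

Now let $X$ be as in the statement. For large $R$ we have
$\mathcal V(X)\leq\beta$, and $\mathcal V\geq-\beta$ on the unit ball about
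$X$. Hence $\mathcal V+3\beta\,d(X,\cdot)$ has an interior minimum $X'$ on
that ball. There $\mathcal V(X')\leq\mathcal V(X)$ and
$\|d\mathcal V\|\leq3\beta$. For small $\beta$, the first paragraph makes
$L(X')/|\Si|$ small, and then \eqref{core} makes $V_C(X')/|\Si|$ small.
\end{proof}

Given $x\in\Si$, choose coordinates in which $x$ lifts to $0$ and
$\Pi(0)=(0,1)$. Then $\DD\subset\Omega$ and $\rho_T(0)=2$. For
$\beta\leq\frac12$, call $x$ \emph{$\beta$-flat} if $\Lambda$ is within
Hausdorff distance $\beta$ of the unit circle. In that case
$\infty\in\Omega$, and we denote its image in $\Si$ by $x^*$. The points $x$
and $x^*$ are the \emph{poles} of $x$. We call $x$ \emph{folded} if its
poles lie in the same component of $\Si$.

\begin{lemma}\label{mostflat}
For fixed $\beta$, the points which are not $\beta$-flat have area at most
$C(\beta)(V_C+L)$.
\end{lemma}

\begin{proof}
In the coordinates above, let $a(x)$ be the volume of $\cH\cap B(\Pi(0),1)$.
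Unfolding and \eqref{fiber} give $\int_\Si a\,dA\leq4\pi e^2V_C$. By
Chebyshev's inequality it suffices to show that $\Lambda$ converges to the
unit circle whenever $a(x)\to0$ and $\rho(0)\to2$. A Hausdorff limit of
$\Lambda$ contains the circle. Otherwise $\Omega$ would contain a fixed
domain strictly larger than $\DD$, and the Schwarz lemma would keep
$\rho(0)$ away from $2$. It contains no other point, since otherwise the
limit of $\cH$ would contain a solid tetrahedron with $(0,1)$ on one face.
\end{proof}

\begin{lemma}\label{flat}
For each $\theta\in(0,\frac12)$ there is $\beta\leq\theta$ such that the
following holds if $\inj\Si\geq1/\beta$, the points $x,x'$ are
$\beta$-flat, and $p$ is a pole of $x$.
\begin{enumerate}
\item Each point within distance $1$ of $x$ is $\theta$-flat, and is folded
if and only if $x$ is.
\item If $d(\Pi x,\Pi x')\leq3$, then
$d(p,p')\leq d(\Pi x,\Pi x')+\theta$ for some pole $p'$ of $x'$.
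\item If $p'$ is a pole of $x'$ and $d(p,p')\leq20$, then
$d(\Pi x,\Pi x')\leq d(p,p')+\theta$.
\item $d(x,x^*)>20$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a sequence with $\beta\to0$, in the coordinates attached to $x$.
Locally uniformly off the unit circle, $\rho$ converges to the hyperbolic
metrics of the two complementary discs, by kernel convergence. Since the
hulls converge, $\Pi$ converges there to the orthogonal projection onto the
hemisphere over the circle. This projection is an isometry on each disc.
Part (1) follows.

For (2) and (3), choose lifts realizing the given distance. In (2), the
coordinate changes from $x$ to $x'$ subconverge to an isometry preserving
the circle. So the poles of $x'$ converge to the two points which project to
$\lim\Pi x'$, one in each disc. In (3), both $d(\Pi p,\Pi x)$ and
$d(\Pi p',\Pi x')$ tend to $0$, and $d(\Pi p,\Pi p')\leq d(p,p')+o(1)$.

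If (4) fails, some $\gamma\in\Gamma$ takes $\infty$ to within distance $20$
of $0$ in $\Omega$. Eventually $\gamma\neq1$. As in (3), $\gamma$ moves
$(0,1)$ a bounded distance, so it subconverges to an isometry preserving the
circle. Then $\gamma^2$ moves $0$ a bounded distance in $\Omega$. Since
$\Gamma$ is torsion free, this contradicts $\inj\Si\to\infty$.
\end{proof}

A surface which is folded almost everywhere can be described by a graph with
unusually few cycles. An \emph{$A$-model} for a surface $S$ of genus $g$ is
a connected graph $G$ and a measurable map $P$ from $S$ to its vertices such
that:
\begin{itemize}
\item $G$ has at most $Ag$ vertices, degrees at most $A$, and
$b_1(G)\leq3g/2$;
\item $d_G(Px,Px')\leq A$ when $d(x,x')\leq1$, and each fiber of $P$ has
area at most $A$.
\end{itemize}

\begin{proposition}\label{dichotomy}
There is an absolute constant $A$ such that for all $\alpha,\kappa>0$ there
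is $\ep>0$ with the following property. Let $S_\pm$ be connected surfaces of
genus $g$ with injectivity radius at least $1/\ep$, Cheeger constant at
least $\kappa$, and no $A$-model. If $X$ is a filling of
$\Si=S_+\sqcup S_-$ with $V_C+L\leq\ep|\Si|$, then $X$ is connected and
$|\{\om<-\eta\}|\leq\alpha g$.
\end{proposition}

\begin{proof}
We begin by choosing constants. Suppose $a,b,c\in\HH^2$ have mutual
distances at least $\frac12$, that $|ab|\leq4$, and that some $o\in[a,b]$
satisfies $|oc|\leq\min(|oa|,|ob|)$. Then $|ac|\leq|ao|+|oc|\leq|ab|$, and
equality throughout would force $c=b$ or $c=a$. By symmetry and compactness
there is $\theta\in(0,\frac12)$ such that always
\begin{equation}\label{block}
\max(|ac|,|bc|)\leq|ab|-3\theta.
\end{equation}
Lemma~\ref{flat} applied to $\theta$ gives $\beta$, and applied to $\beta$
gives $\beta'$. We may assume $\log(1+\beta')\leq\eta$.

By Lemma~\ref{mostflat}, the points which are not $\beta'$-flat have area at
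most $C\ep g$. Among the $\beta'$-flat points of $S_+$, the folded and the
unfolded ones are at distance at least $1$ from each other. By the coarea
formula and the Cheeger bound, one of these two sets has area at most
$C\ep g/\kappa$. The same holds on $S_-$. If $x$ is $\beta'$-flat and
unfolded, then $X$ is connected, and $\{|\zeta|>1+\beta'\}$ lies over the
component of $\Si$ not containing $x$. Since $\rho(0)\leq2$, \eqref{omega}
then gives $\om(x)\geq-\log(1+\beta')\geq-\eta$. It therefore suffices to
construct an $A$-model for $S_+$, assuming that all of $S_+$ outside a set
of area $\ep'g$ is $\beta'$-flat and folded, with $\ep'$ small.

Let $\cN$ be a maximal 1-separated subset of $\Pi(S_+)\subset X$. For
$q\in\cN$ choose $x_q\in S_+$ with $\Pi x_q=q$. Since $\Pi$ is 5-Lipschitz,
the balls $B(x_q,\frac1{10})$ are disjoint, so $\#\cN\leq Cg$. Call $q$ good
if $x_q$ is $\beta$-flat and folded. By Lemma~\ref{flat}(1), at most
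$C\ep'g$ points of $\cN$ are not good.

We use a variant of the relative neighborhood graph of \cite{T}. Join
distinct $q,q'\in\cN$ if $d(q,q')\leq3$ and no $q''\in\cN$ satisfies
\begin{equation}\label{rng}
\max\big(d(q,q''),d(q',q'')\big)\leq d(q,q')-\theta.
\end{equation}
By induction on the distance, any two points of $\cN$ at distance at most
$3$ are joined by a path of at most $2^{\lceil3/\theta\rceil}$ edges.
Packing in $\HH^3$ bounds the degrees, so there are at most $C_2g$ edges.
Fix an integer $k\geq8C_2$, and let $G$ be a maximal spanning subgraph with
no cycle of length at most $k$. The ends of each deleted edge are within
distance $k$ in $G$. So $G$ is connected, because $\Pi(S_+)$ is. Let $P(x)$
be a point of $\cN$ nearest to $\Pi x$. By \eqref{fiber}, all the conditions
for a model hold with an absolute $A$, except possibly the bound on
$b_1(G)$.

Let $G'$ be the subgraph spanned by the good points, with $V'$ vertices and
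$E'$ edges. For each edge $qq'$ of $G'$, parts (2) and (4) of
Lemma~\ref{flat} match the poles of $x_q$ with those of $x_{q'}$ by two
geodesic segments of length at most $d(q,q')+\theta$. This draws a double
cover $\widetilde G$ of $G'$ on $S_+$. By parts (3) and (4), its vertices
are $\frac12$-separated.

The drawing is an embedding. Otherwise a vertex $c$ lies inside an edge
$ab$, or two edges with distinct ends cross at a point $o$. In the second
case let $c$ be the end nearest to $o$, and let $ab$ be the other edge. In
both cases \eqref{block} holds. If $a,b,c$ lie over $q,q',q''$, then
Lemma~\ref{flat}(3) gives \eqref{rng}, a contradiction.

Discard the tree components of $\widetilde G$ and repeatedly remove leaves.
This does not decrease the number of edges minus the number of vertices. A
regular neighborhood of what remains has total genus at most $g$, and each
of its boundary circles runs along more than $k$ edges. Euler's formula
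gives $2E'-2V'\leq2g+4E'/k$. Hence
$$
b_1(G)\leq E'-V'+C\ep'g+1\leq\tfrac54g+C\ep'g+1\leq\tfrac32g,
$$
since $\ep'$ is small and a large injectivity radius forces $g$ to be large.
\end{proof}

\section{Random Surfaces}\label{random}

Give $\cM_g$ the Weil--Petersson probability measure. We call a property
\emph{typical} if its probability tends to $1$ as $g\to\infty$. Mirzakhani
\cite{Mi} proved that the Cheeger constant is typically at least $1/20$.

Let $V_{g,b}(\ell)$ be the volume of the moduli space of surfaces of genus
$g$ with boundary lengths $\ell_1,\dots,\ell_b$, and set
$V_{g,b}=V_{g,b}(0)$. From \cite[\S3]{Mi} we use
$$
V_{g,b}(\ell)\leq e^{\sum\ell_i/2}\,V_{g,b},\qquad
V_{g-1,b+4}\leq V_{g,b+2}.
$$
For fixed $b$, Mirzakhani and Zograf \cite{MZ} proved
\begin{equation}\label{volumes}
V_{g,b}\asymp n!\,(4\pi^2)^n\,n^{-3/2},\qquad n=2g-2+b.
\end{equation}
The second inequality above reduces any $b$ to $b\leq3$, so the upper bound
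in \eqref{volumes} is uniform in $b$.

\begin{proposition}\label{robust}
For each $\ep>0$ there are $M,\delta>0$ such that a typical surface either
has $\inj S<M$ or is $(\ep,\delta)$-robust.
\end{proposition}

\begin{proof}
Take $M=\max(40/\ep,10)$. Consider systems of $b$ disjoint simple closed
geodesics, of total length at most $Mm$, which form the common boundary of
two complementary connected subsurfaces, one of Euler characteristic $-m$.
The genera $g_1,g_2$ of the two sides are determined by $m$ and $b$. By
Mirzakhani's integration formula (see \cite{Mi}), the expected number of
such systems is at most
$$
C\sum_b\frac{V_{g_1,b}V_{g_2,b}}{V_{g,0}}\,e^{Mm}\frac{(Mm)^{2b}}{(2b)!}
\leq Ce^{2Mm}\binom{2g-2}m^{-1}\leq C\left(\frac{e^{2M}m}{g}\right)^m.
$$
The sum over $1\leq m\leq\frac12e^{-2M}g$ tends to $0$. So we may assume
that $S$ has no such system in this range, that its Cheeger constant is at
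least $1/20$, and that $\inj S\geq M$.

A union of $n\leq\delta g$ unit balls lies in a union $U$ of at most $n$
balls with 1-separated centers, radii slightly greater than $2$, and
boundaries in general position. Then $\partial U$ has length at most $25n$,
and $b_1(U)\leq Cn$ by the nerve lemma. Cut $S$ along the geodesics
homotopic to the essential components of $\partial U$. The pieces of area at
most $|S|/2$ have total area at most $1000n$. For small $\delta$ there is
therefore one larger piece $Q$.

Each component of $S\setminus Q$ is a single geodesic, or a subsurface with
connected complement whose Euler characteristic $-m_i$ lies in the range
above. Hence $\sum m_i\leq25n/M$. Also $Q$ has at most $50n/M$ boundary
circles. So its genus is at least $g-40n/M\geq g-\ep n$. Some component of
$S\setminus\partial U$ has the same genus as $Q$. It cannot lie in $U$,
since $b_1(U)\leq C\delta g$, so it lies in the complement.
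\end{proof}

\begin{proposition}\label{nomodel}
For each $A$, a typical surface either has $\inj S<10$ or has no $A$-model.
\end{proposition}

\begin{proof}
Here $C$ may depend on $A$. We first show that Teichm\"uller balls of a
small absolute radius $r_0$ have Weil--Petersson volume at most $C^g$. By
the Ahlfors--Weill theorem and the Schwarz lemma for the Bers embedding
(see \cite{Le}), such a ball lies in the image of the set of harmonic
Beltrami differentials with $\|\mu\|_\infty\leq\frac12$. This set is a ball
in a normed space of real dimension $N=6g-6$, so it is covered by $(3/s)^N$
balls of any small radius $s$. Its map to Teichm\"uller space is
$C$-Lipschitz for the Teichm\"uller metric, and so $C\sqrt g$-Lipschitz for
the Weil--Petersson metric (\cite{Li}). Letting $s\to0$ bounds the volume of
the image by that of a Euclidean $N$-ball of radius $C\sqrt g$, which is at
most $C^g$.

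The graph of a model consists of a tree with at most $Ag$ vertices and at
most $3g/2$ further edges. So the number of possible graphs is at most
$$
C^g\sum_{j\leq3g/2}\binom{\lceil Ag\rceil^2}{j}\leq C^gg^{3g/2}.
$$
Fix one of them, $G$, and let $S$ have $\inj S\geq10$ and a model $(G,P)$.
Take a Delaunay triangulation of a maximal 1-separated subset of $S$. Its
triangles have sides in $[1,2]$ and circumradius at most $1$, so they range
over a compact family of nondegenerate triangles. Hence the simplicial
complex, with its edge lengths recorded to a small absolute accuracy,
determines $S$ up to orientation and Teichm\"uller distance $r_0$.

The balls of radius $\frac12$ about the vertices $x_i$ are disjoint, and $P$
maps each into the ball of radius $A$ about $P(x_i)$. By the bound on
fibers, at most $C$ of the $x_i$ have the same image. Label each $x_i$ by
$P(x_i)$ and an index at most $C$. Adjacent vertices have images within
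distance $2A$ in $G$. So for each label there are only $C$ possibilities for
the triangles containing it and their recorded lengths. Thus $G$ accounts
for at most $C^g$ balls of radius $r_0$.

The surfaces in question therefore have total volume at most
$C^gg^{3g/2}$, while $V_{g,0}\geq c^gg^{2g}$ by \eqref{volumes}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fuchsian}]
A surface $S'$ within Teichm\"uller distance $1$ of $S$ or $\Sb$ is
bilipschitz to $S$ with an absolute constant. So the injectivity radius, the
Cheeger constant, and the constants in the definitions of robustness and of
a model change in a controlled way. By Propositions~\ref{robust} and
\ref{nomodel}, there are absolute constants $M,\delta,\kappa$ such that for
typical $S$ with $\inj S\geq M$, every such $S'$ is $(\ep_0,\delta)$-robust,
has Cheeger constant at least $\kappa$, and has no $A$-model, where $A$ is
the constant of Proposition~\ref{dichotomy}. We also discard the null set of
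surfaces with nontrivial automorphisms, so that $S\sqcup\Sb$ has only one
Fuchsian filling.

Let $\ep$ be given by Proposition~\ref{dichotomy} for this $\kappa$ and
$\alpha=c_0\delta$. Choose $R\geq M$ so large that Proposition~\ref{deform}
holds, and that $\inj S\geq R$ implies $\inj S'\geq\max(R_0,1/\ep)$. By
\cite{MP}, the discarded surfaces have relative volume tending to $0$ in
$\cM_g^R$.

Let $X$ be a filling of $\Si=S\sqcup\Sb$ with $V_R(X)\leq|\Si|/R$, and let
$X'$ be given by Proposition~\ref{deform}. By Proposition~\ref{dichotomy},
$X'$ is connected and satisfies $|\{\om<-\eta\}|\leq c_0\delta g$. For later
use we record that
\begin{equation}\label{connected}
V_R(X)\leq|\Si|/R\quad\Longrightarrow\quad X\text{ is connected}.
\end{equation}
If also $V_R(X)<c_0$, then $V_R(X')<c_0$, and Proposition~\ref{local} shows
that $X'$ is quasi-Fuchsian. Hence so is $X$. Proposition~\ref{gap}
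completes the proof.
\end{proof}

\section{Thin Handles}\label{handles}

Fix a filling $X_0$ of a surface $Y$, and projective coordinates $z_1,z_2$
on two disjoint discs $\{|z_i|\leq1\}$ in $Y$. Remove from $X_0$ the
half-spaces over $\{|z_i|<\sigma\}$, and glue the two boundary planes by
$z_1z_2=\sigma^2$. This gives a filling $X_\sigma$ of a surface
$\Si_\sigma$. The \emph{neck} of $\Si_\sigma$ is the annulus
$\sigma<|\zeta|<1/\sigma$, where $\zeta=z_1/\sigma$. In this section
constants may depend on $X_0$ and the discs.

The divergence in the first part of the next proposition is a known
phenomenon (\cite{BC,SW}). What we need in addition is the second part,
where the error is uniform over all fillings.

\begin{proposition}\label{neck}
As $\sigma\to0$, the following hold.
\begin{enumerate}
\item $V_R(X_\sigma)\to-\infty$, whereas $V_R(X)\geq-C$ for all fillings $X$
of $\Si_\sigma$ in which the neck is not null-homotopic.
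\item Every other filling $X$ of $\Si_\sigma$ yields a filling $X^\bullet$
of $Y$, homeomorphic to $X$ cut along a disc, such that
$$
V_R(X)-V_R(X_\sigma)=V_R(X^\bullet)-V_R(X_0)+o(1)
$$
uniformly in $X$. If $X^\bullet=X_0$, then $X=X_\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose a filling $X$ contains a properly embedded geodesic plane, and that
near the boundary circle of the plane $h$ is the visual metric from a point
$q$ of the plane. Cut along the plane and attach two half-spaces. This gives
a convex cocompact manifold $X^\circ$, and $h$ extends by round hemispheres
to a metric $h^\circ$. Near the circle and the hemispheres, the geodesic
defining function is $2e^{-d(q,\cdot)}$. So $W(X^\circ,h^\circ)-W(X,h)$ is
the value of $W$ for $\HH^3$ with the round metric. If all boundary genera
are at least $2$, \eqref{VRm} gives
\begin{equation}\label{additive}
V_R(X)=V_R(X^\circ)+\tfrac14\big(m(h^\circ)-m(h)\big)+C_3,
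\end{equation}
where $C_3$ is a universal real number.

Let $N=\{\frac18\leq|\zeta|\leq8\}$. Choose a smooth conformal metric
$h_\sigma$ on $\Si_\sigma$ which is independent of $\sigma$ outside the neck
and on $N$, equals $|d\zeta|^2/|\zeta|^2$ on the rest of the neck, and
equals the round metric $4|d\zeta|^2/(1+|\zeta|^2)^2$ for
$\frac14\leq|\zeta|\leq4$. Cutting along $|\zeta|=1$ gives a conformal
metric $h_\sigma^\circ$ on $Y$, and
\begin{equation}\label{model}
V_R(X_\sigma)=V_R(X_0)+\tfrac14\big(m(h_\sigma^\circ)-m(h_\sigma)\big)+C_3.
\end{equation}

Test $J_{h_\sigma^\circ}$ with the function equal to
$\log\max(|z_i|,8\sigma)$ on the discs and to $0$ elsewhere. Each cap
$\{|z_i|\leq8\sigma\}$ has total curvature $2\pi$, so
$m(h^\circ_\sigma)\leq4\pi\log\sigma+C$. On the other hand
$m(h_\sigma)\geq-C$. Indeed, the flat cylinders contribute nonnegatively to
$J_{h_\sigma}$. The fixed region $N$ has total curvature zero, and each
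component outside the neck has negative total curvature, so their
contributions are bounded below by the inequalities of Poincar\'e and
Jensen. Thus $V_R(X_\sigma)\to-\infty$.

The surfaces $\Si_\sigma$ converge to a stable curve with one node. So every
essential loop shorter than some fixed length is homotopic to a power of the
core of the neck. If the neck is not null-homotopic in $X$, neither are
these powers. Then the injectivity radius of $\Omega$ is bounded below, and
\eqref{core} and \eqref{koebe} give $V_R(X)\geq-C$. This proves (1).

Now suppose the neck is null-homotopic in $X$. It lifts to $\Omega$ by a
univalent map $f$ whose image is disjoint from its translates. Normalize $f$
to fix $1,i,-1$. These maps form a normal family, and every univalent map
of $\mathbb C\setminus\{0\}$ is M\"obius. So $f$ tends smoothly to the
identity on $N$, uniformly in $X$. For small $\sigma$ the image of $f$
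contains the unit circle, and the hemisphere over this circle projects to an
embedded plane in $X$.

Modify $h_\sigma$ conformally within $N$, by $o(1)$ in $C^3$, to a metric
$h$ which equals the pullback by $f$ of the round metric for
$\frac12\leq|\zeta|\leq2$. Then \eqref{additive} applies. By interpolating
between $f$ and the identity, we identify $\partial X^\circ$ with $Y$ in
such a way that $h^\circ-h_\sigma^\circ$ is supported in the two caps and is
$o(1)$ in $C^3$ relative to $h_\sigma^\circ$.

We claim that $m(h)-m(h_\sigma)$ and $m(h^\circ)-m(h_\sigma^\circ)$ are
$o(1)$. Near $N$ and the caps, all four metrics have bounded geometry. An
isothermal disc lifts univalently to the universal cover $\DD$. So the
Schwarz lemma and Koebe's distortion theorem bound $e^\om$ and $|\nabla\om|$
on these regions, for each of the four minimizers $\om$. On each region the
two metrics being compared have the same total curvature, so the mean value
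of $\om$ cancels in the difference of the curvature terms. Evaluating each
functional at the minimizer of the other proves the claim.

The conformal boundary of $X^\circ$ is at Teichm\"uller distance $o(1)$ from
$Y$. Let $X^\bullet$ be the deformation with boundary $Y$. The variation
formula and \eqref{koebe} give $V_R(X^\bullet)=V_R(X^\circ)+o(1)$.
Subtracting \eqref{model} from \eqref{additive} yields the formula in (2).

Finally, $X$ is recovered topologically from $X^\bullet$ by attaching a
1-handle along the two discs. So if $X^\bullet=X_0$, there is a
homeomorphism from $X$ to $X_\sigma$ whose boundary map is isotopic to the
identity of $\Si_\sigma$. Uniqueness of deformations gives $X=X_\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Call a filling an isolated minimizer if the volumes of all other fillings of
its boundary exceed its own by a fixed positive amount. By
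Proposition~\ref{neck}, if $X_0$ is an isolated minimizer, then so is
$X_\sigma$ for small $\sigma$. Cutting a handlebody along a disc gives a
union of handlebodies. So if all fillings of $Y$ by unions of handlebodies
have volume at least $V_R(X_0)+D$, then all handlebody fillings of
$\Si_\sigma$ have volume at least $V_R(X_\sigma)+D-1$ for small $\sigma$.

Let $S$ be a surface of genus $\lfloor g/2\rfloor$ as in
Theorem~\ref{fuchsian}, and let $X_0$ be the Fuchsian filling of
$Y=S\sqcup\Sb$. It is an isolated minimizer, and by \eqref{connected} we may
take $D=|Y|/R$. Attach a thin handle joining the two components of $Y$. If
$g$ is odd, apply the construction once more to the result. We obtain a
connected surface $\Si$ of genus $g$ with an isolated minimizer $X_\Si$,
whose volume is less than that of every handlebody filling by at least
$D-2$. The group $\pi_1(X_\Si)$ contains $\pi_1(S)$, so $X_\Si$ is not a
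handlebody.

By the variation formula and \eqref{koebe}, the volumes of all fillings are
uniformly Lipschitz near $\Si$ in Teichm\"uller space. Hence the same
conclusions hold on a neighborhood of $\Si$, with $D-3$ in place of $D-2$.
For large $g$ we have $D-3\geq g/R$, so we may take $c=1/R$.
\end{proof}

\begin{thebibliography}{MaRW}

\bibitem[AMO]{AMO} V. Agostiniani, L. Mazzieri and F. Oronzio, \emph{A
Green's function proof of the positive mass theorem}, Comm. Math. Phys. 405
(2024).

\bibitem[BBB]{BBB} M. Bridgeman, J. Brock and K. Bromberg, \emph{Schwarzian
derivatives, projective structures, and the Weil--Petersson gradient flow
for renormalized volume}, Duke Math. J. 168 (2019), arXiv:1704.06021.

\bibitem[BC]{BC} M. Bridgeman and R. Canary, \emph{Renormalized volume and
the volume of the convex core}, arXiv:1502.05018.

\bibitem[CFG]{CFG} S.-Y. A. Chang, H. Fang and C. R. Graham, \emph{A note on
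renormalized volume functionals}, Differential Geom. Appl. 33 (2014).

\bibitem[CGS]{CGS} T. Cremaschi, V. Giovannini and J.-M. Schlenker,
\emph{Filling Riemann surfaces by hyperbolic Schottky manifolds of negative
volume}, arXiv:2405.07598.

\bibitem[DE]{DE} A. Douady and C. Earle, \emph{Conformally natural extension
of homeomorphisms of the circle}, Acta Math. 157 (1986).

\bibitem[FKM]{FKM} A. Fletcher, J. Kahn and V. Markovic, \emph{The moduli
space of Riemann surfaces of large genus}, Geom. Funct. Anal. 23 (2013).

\bibitem[GPY]{GPY} L. Guth, H. Parlier and R. Young, \emph{Pants
decompositions of random surfaces}, Geom. Funct. Anal. 21 (2011).

\bibitem[KS]{KS} K. Krasnov and J.-M. Schlenker, \emph{On the renormalized
volume of hyperbolic 3-manifolds}, Comm. Math. Phys. 279 (2008).

\bibitem[KOP]{KOP} K. Kr\"oncke, F. Oronzio and A. Pinoy, \emph{Green
functions and a positive mass theorem for asymptotically hyperbolic
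3-manifolds}, preprint, 2025.

\bibitem[Le]{Le} O. Lehto, \emph{Univalent Functions and Teichm\"uller
Spaces}, Springer, 1987.

\bibitem[Li]{Li} M. Linch, \emph{A comparison of metrics on Teichm\"uller
space}, Proc. Amer. Math. Soc. 43 (1974).

\bibitem[MaRW]{MaRW} D. Marolf, M. Rota and J. Wien, \emph{Handlebody phases
and the polyhedrality of the holographic entropy cone}, arXiv:1705.10736.

\bibitem[MT]{MT} K. Matsuzaki and M. Taniguchi, \emph{Hyperbolic Manifolds
and Kleinian Groups}, Oxford University Press, 1998.

\bibitem[MRW]{MRW} H. Maxfield, S. Ross and B. Way, \emph{Holographic
partition functions and phases for higher genus Riemann surfaces},
arXiv:1601.00980.

\bibitem[Mi]{Mi} M. Mirzakhani, \emph{Growth of Weil--Petersson volumes and
random hyperbolic surfaces of large genus}, J. Differential Geom. 94 (2013).

\bibitem[MP]{MP} M. Mirzakhani and B. Petri, \emph{Lengths of closed
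geodesics on random surfaces of large genus}, Comment. Math. Helv. 94
(2019), arXiv:1710.09727.

\bibitem[MZ]{MZ} M. Mirzakhani and P. Zograf, \emph{Towards large genus
asymptotics of intersection numbers on moduli spaces of curves}, Geom.
Funct. Anal. 25 (2015).

\bibitem[S1]{S1} J.-M. Schlenker, \emph{The renormalized volume and the
volume of the convex core of quasifuchsian manifolds}, Math. Res. Lett. 20
(2013).

\bibitem[S2]{S2} J.-M. Schlenker, \emph{Volume functions and boundary data
of 3-dimensional hyperbolic manifolds}, arXiv:2510.05627.

\bibitem[SW]{SW} J.-M. Schlenker and E. Witten, \emph{No ensemble averaging
below the black hole threshold}, arXiv:2202.01372.

\bibitem[St]{St} D. Stern, \emph{Scalar curvature and harmonic maps to
$S^1$}, J. Differential Geom. 122 (2022).

\bibitem[T]{T} G. Toussaint, \emph{The relative neighbourhood graph of a
finite planar set}, Pattern Recognition 12 (1980).

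\bibitem[VP1]{VP1} F. Vargas Pallete, \emph{Continuity of the renormalized
volume under geometric limits}, preprint, 2016.

\bibitem[VP2]{VP2} F. Vargas Pallete, \emph{Upper bounds on renormalized
volume for Schottky groups}, arXiv:1905.03303.

\bibitem[Y]{Y} X. Yin, \emph{On non-handlebody instantons in 3D gravity},
J. High Energy Phys. (2008).

\end{thebibliography}

\end{document}
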